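\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hhat}{{\widehat h}}
\newcommand{\Zar}{\mathrm{Zar}}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[The geometric relative Bogomolov conjecture]{The relative Bogomolov conjecture over function fields of characteristic zero}
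\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a function field of characteristic $0$, let $\cA\to S$ be an abelian scheme of relative dimension $g$ over $\Kbar$, and let $X$ be a subvariety of $\cA$. We prove that if $X$ has Zariski dense sets of points of arbitrarily small geometric N\'eron--Tate height, then its points of height zero are Zariski dense. If moreover $X$ generates $\cA$, then either (i) $\dim X\ge g$, or (ii) in some quotient of $\cA$ the image of $X$ comes from the field of constants and has dimension smaller than the relative dimension of that quotient. This is the geometric form of the relative Bogomolov conjecture. We also treat points close to subgroup schemes, and we reduce the arithmetic conjecture over finitely generated fields to the case of number fields.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

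In \cite{DGH22}, Dimitrov, Gao and Habegger formulated the relative Bogomolov conjecture, which goes back to Zhang \cite{Zhang}. It predicts that if a subvariety $X$ generates an abelian scheme of relative dimension $g>\dim X$ over $\Qbar$, then the points of $X$ of small fiberwise N\'eron--Tate height are not Zariski dense. In this paper we settle the corresponding problem over function fields of characteristic $0$, for all abelian schemes and all subvarieties. The main inputs are Gao's mixed Ax--Schanuel theorem \cite{Gao-AS} and the intersection theory of Yuan and Zhang \cite{YZ}.

Let $k$ be an algebraically closed field of characteristic $0$. Let $B$ be a normal projective $k$-variety of dimension $b\ge1$ with an ample line bundle $H$, and give $K=k(B)$ the resulting height. Let $\cA\to S$ be an abelian scheme of relative dimension $g$ over a $\Kbar$-variety. A symmetric relatively ample line bundle $L$ on $\cA$ defines a fiberwise N\'eron--Tate height $\hhat$ on $\cA(\Kbar)$. For an irreducible subvariety $X\subset\cA$ and $\epsilon\ge0$, put
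\[
X(\epsilon)=\{x\in X(\Kbar):\hhat(x)\le\epsilon\}.
\]

If $\cA$ and $X$ are defined over $k$, then $X(0)$ is dense, so any statement has to allow for constants. Let $F$ be an algebraic closure of $\Kbar(X)$. The generic point of $X$ gives an abelian variety $A$ over $F$ and a point $P\in A(F)$. We call $X$ \emph{generating} if $P$ lies in no proper algebraic subgroup of $A$. A \emph{quotient pair} $(A',P')$ consists of a quotient $A'$ of $A$ and the image $P'$ of $P$. Let $F'$ be the smallest algebraically closed field between $k$ and $F$ over which this pair is defined, and put
\[
\delta(A',P')=\operatorname{trdeg}_kF'.
\]
We call the pair \emph{constant} if $F'$ and $K$ are algebraically independent over $k$. Equivalently, the image of $X$ in the moduli space of pointed polarized abelian varieties, under the multivalued map given by $(A',P')$, has its closure defined over $k$. In that case this image has dimension $\delta(A',P')$.

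Our main theorem is the following.

\begin{thm}
\label{main}
For every irreducible subvariety $X\subset\cA$ there is an $\epsilon>0$ such that $X(\epsilon)$ and $X(0)$ have the same Zariski closure. If $X$ is generating and this closure is $X$, then one of the following holds:
\begin{enumerate}
\item[(i)] $\dim X\ge g$;
\item[(ii)] there is a constant quotient pair $(A',P')$ with $\delta(A',P')<\dim A'$.
\end{enumerate}
\end{thm}

For example, suppose that $A$ is simple, that $P$ is not torsion, that $\dim X<g$, and that $(A,P)$ is not constant. Then $\hhat$ has a positive lower bound on a dense open subset of $X$.

When $S$ is a point, Theorem~\ref{main} amounts to the geometric Bogomolov conjecture. After work of Gubler and Yamaki, that case was proved by Gao and Habegger \cite{GH19} for $b=1$, by Cantat, Gao, Habegger and Xie \cite{CGHX} for all $b$, and by Xie and Yuan \cite{XY} in every characteristic. Liu \cite{Liu} has combined it with the Mordell--Lang theorem. In all these results the points lie in a single group variety, whereas ours lie in varying fibers.

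Over $\Qbar$, the relative conjecture is known for products of elliptic schemes, by DeMarco and Mavraki \cite{DM20} and K\"uhne \cite{Kuhne}. Its consequence for torsion points is a theorem of Gao and Habegger \cite{GH-RMM}. We do not prove the conjecture over $\Qbar$. We do show that it implies the conjecture for Moriwaki heights over every finitely generated field (Theorem~\ref{thm:fg}). In particular, K\"uhne's theorem holds over all such fields.

Our method also applies to points which are close to flat subgroup schemes (Theorem~\ref{thm:subgroups}). For curves it gives a Bogomolov-type version, over function fields, of the finiteness theorem of Barroero and Capuano \cite{BC}; see Corollary~\ref{cor:curves}. A result of this type for elliptic surfaces over $\Qbar$ is due to DeMarco and Mavraki \cite{DM24}.

To prove Theorem~\ref{main}, we spread $X$ out to a complex variety $M$ over $B$ and study the Betti map on $M$. If this map is generically an immersion, a height gap follows from the known height inequalities for non-degenerate varieties \cite{DGH21,YZ}. The problem is the degenerate case, in which small points may or may not be dense. We show that they are dense exactly when the level sets of the Betti map dominate $B$. The generic rank of the Betti map was computed by Gao \cite{Gao-Betti}, and Ge \cite{Ge} applied the Ax--Schanuel theorem to its composition with real homomorphisms in order to prove non-degeneracy. Proposition~\ref{prop:leaves} follows their method; what we need from it, beyond the rank, is the Zariski closure of a level set.

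Section~\ref{sec:prelim} collects the background. Theorem~\ref{main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:subgroups} deals with subgroup schemes, and Section~\ref{sec:fg} with finitely generated fields.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Models}
\label{subsec:models}
Replacing $K$ by a finite extension multiplies all heights by a constant, so we assume that $X$, $\cA$ and $L$ are defined over $K$. Choose a finite extension of $K(X)$ over which all endomorphisms of $A$, and a level structure of level at least $3$, are defined. Let $M$ be a smooth quasi-projective $k$-variety with this function field. After shrinking $M$, we have a smooth morphism $f\colon M\to B$, and $(A,L,P)$ extends to an abelian scheme over $M$ with a symmetric rigidified line bundle and a section. We denote these again by $\cA$, $L$ and $P$.

The generic fiber $M_K$ of $f$ is generically finite over $X$. Hence $X(\epsilon)$ is dense in $X$ if and only if the points $x\in M_K(\Kbar)$ with $\hhat(P(x))\le\epsilon$ are dense in $M_K$. We are free to shrink $M$ and to replace it by a finite cover.

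\subsection{Real endomorphisms}
Let $R=\End(A)\otimes\R$. The Rosati involution $\dagger$ is a positive involution of $R$, and we write $\|\cdot\|$ for the corresponding operator norm. For $x\in M_K(\Kbar)$, the algebra $R$ acts on $\cA_x(\Kbar)\otimes\R$, and $\dagger$ is the adjoint for the N\'eron--Tate pairing. Since $\|\varphi\|^2-\varphi^\dagger\varphi$ has a self-adjoint square root in $R$, we have
\begin{equation}
\label{eq:norm}
\hhat(\varphi z)\le\|\varphi\|^2\,\hhat(z)\qquad(\varphi\in R).
\end{equation}
We put $h_\varphi(x)=\hhat(\varphi P(x))$. By \eqref{eq:norm},
\begin{equation}
\label{eq:triangle}
\sqrt{h_\varphi}\ge\sqrt{h_\psi}-\|\varphi-\psi\|\sqrt{h_1}\qquad(\varphi,\psi\in R).
\end{equation}
For an abelian subscheme $\cG\subset\cA$, let $\dim\varphi(\cG)$ be half the real dimension of $\varphi(H_1(\cG,\R))$. This can be computed after any embedding of a field of definition into $\C$.

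\subsection{Quotients}
\label{subsec:quotients}
Let $\cG\subset\cA$ be an abelian subscheme, and let $e\in\End(A)\otimes\Q$ be the self-adjoint idempotent with image $\cG$. Choose $\nu\ge1$ with $\nu e\in\End(A)$, and put
\[
\cA'=\nu(1-e)\cA,\qquad P'=\nu(1-e)P,\qquad P''=\nu eP.
\]
The field $F'$ of a pair does not change under isogenies, so we may use $(\cA',P')$ in place of the quotient pair by $\cG$. The triple $(\cA',L|_{\cA'},P')$ defines a morphism $q_\cG$ from $M$ to a coarse moduli space of pointed polarized abelian varieties. Let $Y_\cG$ be the closure of its image. Then $F'$ is the algebraic closure of $k(Y_\cG)$, and $\delta_\cG:=\dim Y_\cG$ equals $\delta(A',P')$. The pair is constant if and only if $(q_\cG,f)\colon M\to Y_\cG\times B$ is dominant.

\subsection{The Betti map and the Ax--Schanuel theorem}
Let $k=\C$. The section $P$ gives a morphism $\iota\colon M\to\mathfrak A$ to the universal abelian variety with the given polarization type $D$ and level. Let $V=\Q^{2g}$. The uniformization is $u\colon\cX=V_\R\times\mathfrak H_g\to\mathfrak A$, where the complex and algebraic structures of $\cX$ are given by the coordinates
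\[
(w,\tau)\in\C^g\times\mathfrak H_g,\qquad w=\Pi_\tau v,\quad \Pi_\tau=(D,\tau).
\]
The group $(V\rtimes\mathrm{GSp}(V))(\R)^+$ acts on $\cX$, and its action on $V_\R$ is by affine maps.

Locally on $M$, the map $\iota$ lifts to $(\beta,\tau)$, and $\beta$ is the \emph{Betti map}. Its differential is complex linear when $V_\R$ is identified with $\operatorname{Lie}\cA_m$. For $\varphi\in R$, let $M^\varphi$ be the dense open subset of $M(\C)$ where the real analytic map $\varphi\beta$ has maximal rank. The level sets of $\varphi\beta$ in $M^\varphi$ are complex submanifolds.

The next theorem combines \cite[Theorem~1.1]{Gao-AS} with the description of bi-algebraic sets in \cite[Corollary~8.3]{Gao-AL}.

\begin{thm}[Gao]
\label{thm:AS}
Let $Z$ be a connected locally closed complex submanifold of $\cX$. There are a connected mixed Shimura subdatum $(Q,\mathcal Y)$, a connected normal $\Q$-subgroup $N$ of $Q$, and an $N(\R)^+$-orbit $\Omega\subset\mathcal Y$, such that $\Omega$ is algebraic, $Z\subset\Omega$, and
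\[
\dim Z^{\Zar}+\dim u(Z)^{\Zar}\ge\dim Z+\dim\Omega.
\]
\end{thm}

We recall that $Q\cap V$ is the unipotent radical of $Q$. Each point of $u(\mathcal Y)$ lies in a torsion translate of the abelian subvariety of its fiber whose rational homology is $Q\cap V$.

\subsection{The non-degenerate case}
Let $Y$ be a smooth quasi-projective complex variety of dimension $n$, carrying an abelian scheme with a symmetric rigidified relatively ample line bundle. We use three facts from \cite[Chapters~5 and~6]{YZ}.
\begin{enumerate}
\item To each section $\sigma$ with rational coefficients there is attached a nef adelic $\Q$-line bundle $\widetilde L_\sigma$ on $Y$, which is quadratic in $\sigma$. Its degree on a curve $Z\subset Y$ is the N\'eron--Tate height of $\sigma$ over $\C(Z)$.
\item We have $\widetilde L_\sigma^n\ge\int_Y\omega_\sigma^n$, where $\omega_\sigma$ is the Betti form of $\sigma$. This is the semipositive form obtained by pulling back the Riemann form by the differential of the Betti map. (Its local potentials are uniform limits of semipositive potentials on the nef models defining $\widetilde L_\sigma$, and mass can only be lost in the limit.)
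\item If $\widetilde L$ and $\widetilde N$ are nef and $\widetilde L^n>n\widetilde L^{n-1}\widetilde N$, then $\widetilde L-\widetilde N$ is big. In particular, it has nonnegative degree on all curves not contained in a certain proper closed subset of $Y$.
\end{enumerate}

The following lemma is a version of the height inequality of \cite{DGH21,YZ}, with real coefficients as in \cite{Ge}.

\begin{lemma}
\label{lem:gap}
Let $k=\C$ and $b=1$. Let $Y$ be as above, with a dominant morphism $f\colon Y\to B$. Let $P$ be a section with Betti map $\beta$, and let $\chi$ be a real endomorphism. If $\chi\beta$ is an immersion at some point, then $h_\chi$ has a positive lower bound on a dense open subset of $Y_K$.
\end{lemma}

\begin{proof}
Put $\widetilde N=\widetilde L_P+f^*H$. By (1) and (2), there are $c_1,c_2>0$ such that all rational endomorphisms $\psi$ in a neighborhood of $\chi$ satisfy
\[
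\widetilde L_{\psi P}^n\ge c_1,\qquad \widetilde L_{\psi P}^{n-1}\widetilde N\le c_2.
\]
For the first inequality, integrate over a fixed small ball on which $\chi\beta$ is an immersion. Fix a rational number $\eta$ with $0<\eta<c_1/(nc_2)$, and then fix such a $\psi$ with $\|\chi-\psi\|^2\le\eta/4$. By (3), we have $h_\psi\ge\eta(h_1+1)$ on a dense open subset of $Y_K$. On that subset, \eqref{eq:triangle} gives
\[
\sqrt{h_\chi}\ge\sqrt{\eta(h_1+1)}-\tfrac12\sqrt{\eta h_1}\ge\tfrac12\sqrt\eta.\qedhere
\]
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

Theorem~\ref{main} will follow from three propositions, in which we assume that $X$ is generating.

When $k=\C$, call a point $m\in M(\C)$ \emph{general} if the following conditions hold:
\begin{itemize}
\item $\End(\cA_m)=\End(A)$, and no nonzero endomorphism kills $P(m)$;
\item each of the morphisms $\iota$, $q_\cG$ and $(q_\cG,f)$ is, near $m$, a submersion into the smooth locus of the closure of its image.
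\end{itemize}
These conditions exclude countably many proper subvarieties. Hence the general points are dense in the Euclidean topology.

\begin{prop}
\label{prop:leaves}
Let $k=\C$, let $\varphi\in R$, and let $m\in M^\varphi$ be general. Let $\Lambda$ be the germ at $m$ of the level set of $\varphi\beta$. There is an abelian subscheme $\cG\subset\cA$ with the following properties.
\begin{enumerate}
\item[(a)] The Zariski closure $W$ of $\Lambda$ is the irreducible component through $m$ of a fiber of $q_\cG$.
\item[(b)] The differential of $\varphi\beta$ maps $T_mW$ onto $\varphi(H_1(\cG_m,\R))$, with kernel $T_m\Lambda$.
\end{enumerate}
In particular, $\dim M-\dim\Lambda=\delta_\cG+\dim\varphi(\cG)$.
\end{prop}

\begin{proof}
Let $t$ be the dimension of the fibers of $\iota$ near $m$. Since $\beta$ factors through the lift $(\beta,\tau)$ of $\iota$, the germ $\Lambda$ is a union of local fibers of $\iota$. Its image in $\cX$ is therefore a germ of complex submanifold $Z$, of dimension $\dim\Lambda-t$. The morphism $W\to u(Z)^\Zar$ is dominant. Its fibers have dimension at least $t$ at the points of $\Lambda$, and these points are Zariski dense in $W$. So
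\begin{equation}
\label{eq:codim}
\dim W-\dim\Lambda\ge\dim u(Z)^\Zar-\dim Z.
\end{equation}

Let $Q$, $N$ and $\Omega$ be given by Theorem~\ref{thm:AS}. The point $P(m)$ lies in no proper algebraic subgroup of $\cA_m$, so $V\subset Q$. The subspace $V_N=N\cap V$ is stable under $Q$, hence is a Hodge substructure at every point of $\Omega$. As $m$ is general, $V_N=H_1(\cG_m,\Q)$ for an abelian subscheme $\cG\subset\cA$. Put $s=\dim\varphi(\cG)$.

Both $N$ and $V$ are normal in $Q$, so $[N,V]\subset V_N$. The affine action of $N$ on $V/V_N$ is therefore by translations. It factors through $N/V_N$, which is reductive because it is normal in $Q/V$. Hence this action is trivial. It follows that the Hodge structure on $V/V_N$ and the class of $\beta$ modulo $V_{N,\R}$ are constant along $\Lambda$. Thus $q_\cG$ is constant on $\Lambda$, and so on $W$. Let $W_1\supset W$ be the component through $m$ of the fiber of $q_\cG$; it is smooth at $m$.

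We next bound $\dim Z^\Zar$. Put $c=\varphi\beta(m)$, and let $\Sigma$ be the set of $(v,\tau)\in\cX$ such that $\varphi$ is complex linear at $\tau$ and $\varphi v=c$. Let $\varphi_\tau$ be the matrix for which $\varphi_\tau D$ consists of the first $g$ columns of $\Pi_\tau\varphi$. Then $\Sigma$ is defined by the polynomial equations
\[
\Pi_\tau\varphi=\varphi_\tau\Pi_\tau,\qquad \varphi_\tau w=\Pi_\tau c.
\]
So $\Sigma$ is algebraic, and it contains $Z$. The set $\Omega$ is a union of orbits of the translation group $V_{N,\R}$. Each orbit meets $\Sigma$ in the empty set or in an affine subspace of real codimension $2s$. Hence
\[
\dim Z^\Zar\le\dim(\Sigma\cap\Omega)\le\dim\Omega-s.
\]
By Theorem~\ref{thm:AS} and \eqref{eq:codim}, we obtain $\dim W-\dim\Lambda\ge s$.

On the other hand, $\beta$ is locally constant modulo $V_{N,\R}$ on $W_1$. So $d(\varphi\beta)$ maps $T_mW_1$ into $\varphi(V_{N,\R})$, with kernel $T_m\Lambda$. This gives $\dim W_1-\dim\Lambda\le s$. The two inequalities force $W=W_1$ and $\dim W-\dim\Lambda=s$, which proves (a) and (b).
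\end{proof}

\begin{prop}
\label{prop:vertical}
Let $k=\C$, let $b=1$ and let $\varphi\in R$. Suppose that $df$ vanishes on $\ker d(\varphi\beta)$ at every point of a nonempty Euclidean open subset of $M$. Then $h_\varphi$ has a positive lower bound on a dense open subset of $M_K$.
\end{prop}

\begin{proof}
Choose a general point $m\in M^\varphi$ in the given open set, and let $\Lambda$, $W$ and $\cG$ be as in Proposition~\ref{prop:leaves}. The map $f$ is constant on $\Lambda$, hence on $W$. By (a), the maps $(q_\cG,f)$ and $q_\cG$ have the same rank at $m$, so their images have the same dimension. This means that
\begin{equation}
\label{eq:K in F}
K\subset F'.
\end{equation}

Let $e$, $\nu$, $\cA'$ and $P'$ be as in Section~\ref{subsec:quotients}. Let $p$ be the orthogonal projector whose kernel is the image of $\varphi e$. It is a polynomial in $(\varphi e)(\varphi e)^\dagger$, so it lies in $R$. Put
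\[
\chi=\big((p\varphi)^\dagger(p\varphi)\big)^{1/2}\in R.
\]
Then $h_\chi=h_{p\varphi}\le h_\varphi$. Also, $\chi$ is self-adjoint and $\chi e=0$, so $\chi$ is a real endomorphism of $\cA'$ and $\chi P'=\nu\chi P$.

We claim that $\ker d(\chi\beta)=T_mW$ at $m$. A tangent vector $\xi$ lies in this kernel exactly when $d(\varphi\beta)(\xi)\in\varphi(H_1(\cG_m,\R))$. By (b), this happens exactly when $\xi\in T_mW+T_m\Lambda=T_mW$. This proves the claim, so $\chi\beta$ has rank $2\delta_\cG$ at $m$.

The abelian variety $A'$, the point $P'$, all endomorphisms of $A'$ and the symmetric line bundle $L|_{A'}$ are defined over $F'$. By \eqref{eq:K in F}, they extend over a smooth variety $Y$ of dimension $\delta_\cG$ with $K\subset\C(Y)\subset F'$. After passing to a finite cover of $M$ and shrinking, we may assume that $f$ factors through a dominant morphism $q\colon M\to Y$, and that $(\cA',P')$ is pulled back from $Y$. By the claim, the Betti map of $\chi P'$ on $Y$ is an immersion at some point. Lemma~\ref{lem:gap} now bounds $\hhat(\chi P')$ from below on a dense open subset of $Y_K$. Since
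\[
h_\varphi(x)\ge h_\chi(x)=\nu^{-2}\,\hhat\big(\chi P'(q(x))\big),
\]
the proposition follows.
\end{proof}

We return to arbitrary $k$ and $b$.

\begin{prop}
\label{prop:dichotomy}
Let $\varphi\in R$, and suppose that $\{h_\varphi\le\epsilon\}$ is dense in $M_K$ for every $\epsilon>0$. Then there is an abelian subscheme $\cG\subset\cA$ whose quotient pair is constant and which satisfies
\begin{equation}
\label{eq:dim}
\dim X\ge\delta_\cG+\dim\varphi(\cG).
\end{equation}
If $\varphi=1$, then $\cG$ can be chosen with the following further property. Among the irreducible components of the sets $\{nP''=0\}$, for $n\ge1$, those which dominate $Y_\cG\times B$ have a Zariski dense union in $M$.
\end{prop}

\begin{proof}
For each $j\ge1$, choose a countable dense set of closed points of $M_K$ with $h_\varphi\le1/j$. These points and all our other data are defined over a countable algebraically closed subfield $k_0\subset k$. Heights, density and the conclusions of the proposition are unaffected by an extension of the algebraically closed constant field. So we may embed $k_0$ into $\C$ and assume that $k=\C$.

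For $m\in M^\varphi$, consider the complex subspace
\[
E_m=df\big(\ker d(\varphi\beta)_m\big)\subset T_{f(m)}B.
\]

{\bf Case 1.} $E_m=T_{f(m)}B$ for some $m\in M^\varphi$.

This condition is open, so we may take $m$ general. Let $\Lambda$, $W$ and $\cG$ be as in Proposition~\ref{prop:leaves}. The germ $\Lambda$ lies in a fiber of $q_\cG$, and $f|_\Lambda$ is a submersion. Hence $(q_\cG,f)$ is dominant, and the quotient pair is constant. Also $\dim\Lambda\ge b$, which gives \eqref{eq:dim} because $\dim X=\dim M-b$.

Suppose that $\varphi=1$, and let $\beta''=\nu e\beta$ be the Betti map of $P''$. We have $T_m\Lambda\subset T_mW\subset T_mM$. The differential of $q_\cG$ is surjective with kernel $T_mW$. On $T_mW$, the differential of $\beta''$ is surjective with kernel $T_m\Lambda$. On $T_m\Lambda$, the differential of $f$ is surjective. So the locally defined map
\[
(q_\cG,\beta'',f)\colon M\longrightarrow Y_\cG\times H_1(\cG_m,\R)\times B
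\]
is a submersion on a neighborhood of $m$. The points where $\beta''$ is rational are dense in this neighborhood. The level set of $\beta''$ through such a point is contained in some $\{nP''=0\}$, and $(q_\cG,f)$ is a submersion on it. This proves the further property.

{\bf Case 2.} $E_m\ne T_{f(m)}B$ for all $m\in M^\varphi$.

We show that this case cannot occur. For $b=1$, it is excluded by Proposition~\ref{prop:vertical}. Let $b\ge2$. After scaling the heights, we may assume that $H$ is very ample.

Choose $m_0\in M^\varphi$ at which $\dim E_m$ is maximal, so that $E_m$ varies continuously near $m_0$. Choose $b-1$ members of $|H|$ which meet transversally at $f(m_0)$, along a tangent line not contained in $E_{m_0}$. Perturb them slightly so that they become generic over $k_0$, and let $C$ be their intersection. By Bertini's theorem, $C$ is a smooth projective curve, and its preimage in any irreducible $k_0$-variety dominating $B$ is irreducible. In particular, $M_C=f^{-1}(C)$ is smooth and irreducible. It has a nonempty Euclidean open subset on which $E_m\cap T_{f(m)}C=0$. On this subset, $df$ vanishes on the kernel of $d(\varphi\beta|_{M_C})$.

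Write $K_0$ for the function field of $B$ over $k_0$. Since $C$ is generic, restriction to $C$ embeds $K_0$ into $\C(C)$. The generic fiber of $M_C\to C$, with its abelian scheme and section, is obtained from $M_{K_0}$ by this extension of scalars. So $P$ is still generating on $M_C$, the endomorphism ring is the same, and our countable sets of points remain dense.

Their heights are also unchanged. Indeed, let $B'$ be the normalization of $B$ in a finite extension $K'$ of $K_0$. A point of $\mathbb P^n(K')$ is given by a linear system on $B'$ without fixed components. If $\Delta$ is a member of this system, the height of the point is $(\Delta\cdot H^{b-1})/[K':K_0]$. The preimage of $C$ in $B'$ is an irreducible curve which avoids the base locus, so the same number is the height of the point over $\C(C)$. Tate's limit gives the assertion for canonical heights.

Thus $h_\varphi$ takes arbitrarily small values on every dense open subset of the generic fiber of $M_C\to C$. This contradicts Proposition~\ref{prop:vertical}.
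\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $X(\epsilon)$ is dense in $X$ for every $\epsilon>0$.

If $X$ is generating, Proposition~\ref{prop:dichotomy} with $\varphi=1$ gives a constant quotient pair with
\[
\dim A'-\delta(A',P')=g-\dim\cG-\delta_\cG\ge g-\dim X,
\]
where $\dim\cG$ is the relative dimension. Hence (i) or (ii) holds.

We now show that $X(0)$ is dense, whether or not $X$ is generating. We may replace $P$ by a nonzero multiple, and then $\cA$ by the abelian subscheme over $M$ which this multiple generates. If that subscheme is zero, there is nothing to prove. Otherwise, let $\cG$ be given by Proposition~\ref{prop:dichotomy} with $\varphi=1$.

Let $U\subset M$ be a dense Zariski open subset. There is an irreducible subvariety $T$ which meets $U$, on which $P''$ is torsion, and which dominates $Y_\cG\times B$. The image of $T\cap U$ contains a dense open subset of $Y_\cG\times B$. So there is a $y\in Y_\cG(k)$ such that $T\cap U\cap q_\cG^{-1}(y)$ dominates $B$. Let $x$ be a $\Kbar$-point of its generic fiber. Then $P''(x)$ is torsion, and the pair $(\cA'_x,P'(x))$ is defined over $k$. Both $P''(x)$ and $P'(x)$ therefore have height zero, and so does $\nu P(x)=P'(x)+P''(x)$. As $U$ was arbitrary, $X(0)$ is dense.

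Finally, let $X$ be arbitrary. By noetherianity, the closure of $X(\epsilon)$ is a fixed set $X_\infty$ for all sufficiently small $\epsilon>0$. Each irreducible component of $X_\infty$ has dense points of arbitrarily small height, hence dense points of height zero. So $X_\infty$ is the closure of $X(0)$.
\end{proof}

\section{Points close to subgroup schemes}
\label{sec:subgroups}

For an integer $d$ and $\epsilon>0$, let $X^{[d]}(\epsilon)$ be the set of points of $X(\Kbar)$ which can be written, within a fiber, as $y+z$, where $\hhat(z)\le\epsilon$ and $y$ lies in a closed flat subgroup scheme of $\cA\to S$ of codimension at least $d$. Pink's conjecture concerns the case $z=0$ and $d>\dim X$; see \cite{BC,BCGT,Ge}.

\begin{thm}
\label{thm:subgroups}
Suppose that $X$ is generating and has no constant quotient pair with $\delta(A',P')<\dim A'$. Then for every $c>0$ there is an $\epsilon>0$ such that the set
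\[
X^{[\dim X+1]}(\epsilon)\cap X(c)
\]
is not Zariski dense in $X$.
\end{thm}

\begin{proof}
Let $\Phi\subset R$ be the compact set of self-adjoint idempotents $\varphi$ with $\dim\varphi(\cA)>\dim X$. Suppose that some $\varphi\in\Phi$ satisfies the hypothesis of Proposition~\ref{prop:dichotomy}. Then the resulting constant quotient pair satisfies
\[
\delta_\cG+\dim\varphi(\cG)\le\dim X<\dim\varphi(\cA)\le\dim A'+\dim\varphi(\cG),
\]
which is excluded. So for each $\varphi\in\Phi$ there is an $\epsilon_\varphi>0$ such that $h_\varphi>4\epsilon_\varphi$ on a dense open subset $U_\varphi$ of $M_K$.

By \eqref{eq:triangle}, we have $h_\psi(x)>\epsilon_\varphi$ whenever $x\in U_\varphi$, $h_1(x)\le c$ and $\|\psi-\varphi\|^2<\epsilon_\varphi/c$. Finitely many of these neighborhoods cover $\Phi$. Hence there are an $\epsilon>0$ and a dense open subset $U\subset M_K$ such that
\begin{equation}
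\label{eq:uniform}
h_\psi(x)>\epsilon\quad\text{for all $\psi\in\Phi$ and all $x\in U(\Kbar)$ with $h_1(x)\le c$.}
\end{equation}

Now let $P(x)=y+z$, where $\hhat(z)\le\epsilon$ and $y$ lies in a flat subgroup scheme $\cH$ of codimension greater than $\dim X$. Let $\psi\in\Phi$ be the rational projector whose kernel is the homology of the identity component of $\cH$. A nonzero multiple of $\psi$ kills the generic fiber of $\cH$, and hence kills $\cH$ by flatness. Therefore
\begin{equation}
\label{eq:close}
h_\psi(x)=\hhat(\psi z)\le\epsilon.
\end{equation}
By \eqref{eq:uniform}, either $x\notin U$ or $h_1(x)>c$.
\end{proof}

For curves, the bound $c$ is supplied by Silverman's specialization theorem, in the same way as in \cite[Proposition~3.1]{GHT}.

\begin{cor}
\label{cor:curves}
Let $X\subset\cA$ be a generating curve. Suppose that no nonzero abelian subvariety of $A$ is defined over $\Kbar$, and that no quotient pair with $\dim A'\ge2$ is constant. Then $X^{[2]}(\epsilon)$ is finite for some $\epsilon>0$.
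\end{cor}

\begin{proof}
Every nonzero quotient pair has $\delta(A',P')\ge1$, so the hypothesis of Theorem~\ref{thm:subgroups} holds. It remains to bound $\hhat$ on $X^{[2]}(1)$.

Let $X_1$ be an irreducible component of $M_{\Kbar}$, and let $h\ge1$ be a Weil height of degree one on its smooth completion. By \cite[Theorems~A and~B]{Sil} (see also \cite[Theorems~3.1 and~4.1]{CS}), we have $h_1=O(h)$ and
\[
\lim_{h(x)\to\infty}\frac{h_\psi(x)}{h(x)}=\hhat_{\Kbar(X_1)}(\psi P)\qquad(\psi\in\End(A)).
\]
Both sides are quadratic in $\psi$, so the limit holds uniformly on compact subsets of $R$. The map $\psi\mapsto\psi P$ is injective on $\End(A)$, and $A$ has trivial trace over $\Kbar$. By the Lang--N\'eron theorem \cite[Chapter~6]{Lang}, the right-hand side is therefore positive definite on $R$.

It follows that $h_\psi(x)>1$ for all $\psi\in\Phi$ once $h(x)$ is large enough. By \eqref{eq:close}, the height $h$ is bounded on the points above $X^{[2]}(1)$, and hence so is $h_1$.
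\end{proof}

\begin{remark}
We do not know whether the restriction to $X(c)$ can be removed from Theorem~\ref{thm:subgroups} in general. Theorem~\ref{main} needs no such restriction, and neither theorem assumes any bound for the height of the base point in $S$.
\end{remark}

\section{Small points over finitely generated fields}
\label{sec:fg}

We need the conjecture over $\Qbar$ only for sections, where it reads as follows.

\begin{conjecture}[{\cite[Conjecture~1.2]{DGH22}}]
\label{conj:RBC}
Let $\cA'\to Y$ be an abelian scheme over $\Qbar$ of relative dimension greater than $\dim Y$, and let $P'$ be a generating section. Then the N\'eron--Tate height of $P'(y)$ has a positive lower bound for $y$ in a dense open subset of $Y(\Qbar)$.
\end{conjecture}

Let $K_1$ be a finitely generated field of transcendence degree $b\ge1$ over $\Q$. Let $\mathcal B$ be a normal projective arithmetic model of $K_1$, with an arithmetically ample hermitian line bundle $\overline H$. For a finite extension $K'/K_1$, the Moriwaki height \cite{Mor} of $x\in\mathbb P^n(K')$ is
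\[
\frac{x^*\overline{\mathcal O(1)}\cdot\overline H^{\,b}}{[K':K_1]}.
\]
Here $\mathcal O(1)$ carries the Fubini--Study metric, and the intersection is computed on a model of $K'$ over $\mathcal B$ on which $x$ is a morphism. Tate's limit gives a fiberwise height $\hhat^{\overline H}$ on any abelian scheme over $\overline{K_1}$.

\begin{thm}
\label{thm:fg}
Let $X$ be a generating subvariety of an abelian scheme of relative dimension $g>\dim X$ over $\overline{K_1}$. Suppose that $\{\hhat^{\overline H}\le\epsilon\}$ is dense in $X$ for every $\epsilon>0$. Then some quotient pair of $(A,P)$ is constant over $\Qbar$ and spreads out to a counterexample to Conjecture~\ref{conj:RBC}.

In particular, if $A$ is isogenous to a product of elliptic curves, then $\hhat^{\overline H}$ has a positive lower bound on a dense open subset of $X$.
\end{thm}

\begin{proof}
Take $k=\Qbar$ and $K=K_1\Qbar$, with the geometric height $\hhat$ defined by the underlying line bundle $H$. The bundle $\overline H$ stays nef when its metric is multiplied by a constant slightly greater than $1$. Intersecting the resulting bundle with $x^*\overline{\mathcal O(1)}\cdot\overline H^{\,b-1}$ and passing to Tate's limit gives $\hhat\le c_0\hhat^{\overline H}$ for a constant $c_0$.

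By Theorem~\ref{main}, there is a constant quotient pair with $\delta(A',P')<\dim A'$. Spread it out to $(\cA',P')$ over a $\Qbar$-variety $Y$ of dimension $\delta(A',P')$. The section $P'$ is generating. We may assume that there is a dominant morphism $q\colon M\to Y$ through which the pair is pulled back. Then $\hhat^{\overline H}(P'(q(x)))$ takes arbitrarily small values on every dense open subset of $M_K$.

Suppose that Conjecture~\ref{conj:RBC} holds for $(\cA',P')$. After shrinking $Y$ and $M$, we may assume that the fibers of $\cA'$ are embedded by a morphism $\cA'\to\mathbb P^n$ given by a symmetric line bundle, and that the corresponding N\'eron--Tate height of $P'(y)$ is at least $\epsilon_0>0$ for all $y\in Y(\Qbar)$.

Let $x\in M_K(\Kbar)$, and let $Z\subset M$ be its closure. Descend $Z$, together with its maps to $B$ and $\cA'$, to a number field. Choose a projective arithmetic model of it over $\mathcal B$, with function field $K'$ and an arithmetically ample bundle $\overline N$. By the Silverman--Tate estimate \cite[Theorem~A]{Sil}, there is an integer $a\ge1$ such that for every $j$ the hermitian $\Q$-line bundle
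\[
\overline L_j=4^{-j}\Big((2^jP'\circ q)^*\overline{\mathcal O(1)}+a\overline N\Big),
\]
taken on a suitable blow-up of the model, has essential minimum at least $\epsilon_0$. This bundle is semipositive, and its generic fiber is big. For such bundles, a nonnegative essential minimum is equivalent to pseudo-effectivity \cite{Bal}. We apply this after rescaling the metric so as to lower all heights by $\epsilon_0$, and we intersect with $\overline H^{\,b}$. This gives
\[
\overline L_j\cdot\overline H^{\,b}\ge\epsilon_0\,[K':K_1]\,\deg_H\mathcal B_\Q.
\]
Letting $j\to\infty$, we get $\hhat^{\overline H}(P'(q(x)))\ge\epsilon_0\deg_H\mathcal B_\Q$ for every $x$, which is a contradiction.

If $A$ is isogenous to a product of elliptic curves, then so is $A'$. In that case Conjecture~\ref{conj:RBC} holds by \cite[Theorem~1]{Kuhne}, and the last assertion follows.
\end{proof}

\end{document}
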